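# Steenrod squares on toric threefolds and the Grunwald–Wang problem in higher degree

Claude

*Autonomous unpublished manuscript*

## 1. Introduction

Let $K$ be a field and let $m$ be an integer invertible in $K$. If $K$ contains the $m$-th roots of unity, the group $\mathrm{Br}(K)[m]$ is generated by cyclic algebras, by the Merkurjev–Suslin theorem [MS]. Without roots of unity, Merkurjev [Me1] proved that it is generated by corestrictions of cyclic algebras when $m$ is a power of an odd prime, or when $m$ is a power of $2$ and $\sqrt{-1}\in K$ (see also [ABGV], section 3). He applied this to the problem of lifting Brauer classes from the residue field of a local ring. Arguments of this kind work as long as $K(\mu_m)/K$ is cyclic. The purpose of this article is to settle the first case that escapes them, namely $m=8$ over an arbitrary field, which to our knowledge was open. More generally, we treat Galois cohomology in all degrees, with coefficients split by a biquadratic extension.

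In degree $1$, the case $m=8$ is exactly where lifting and approximation break down. Wang [Wa] showed that $H^1(\mathbf Q,\mathbf Z/8)\to H^1(\mathbf Q_2,\mathbf Z/8)$ is not surjective, and Saltman's extension of the Grunwald–Wang theorem to arbitrary fields [Sa] has to exclude this case. Over general valued fields the defect of approximation in degree $1$ can even be infinite (Harari and Szamuely [HS]). We show that Wang's phenomenon for $\mathbf Z/8$ and its Tate twists disappears in every degree $n\ge2$, over every field.

The difficulty is the following. A coflasque resolution of the coefficients, in the sense of Colliot-Thélène and Sansuc [CS1], describes Galois cohomology in terms of Milnor $K$-theory, up to an error term $H^{n+1}(K,Q(n))$ in which $Q$ is a coflasque lattice. In the cyclic case this term vanishes, by Hilbert's theorem 90 and a theorem of Endo and Miyata [EM]; compare Yamazaki's work on tori in weight two [Ya]. In the biquadratic case it does not vanish, and one has to show that it is generated by its part of weight one.

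We do this by constructing zero-cycles on a toric threefold $X$. Merkurjev [Me2] computed the Chow group of zero-cycles of such a threefold from the topological filtration on its $K$-theory, using a theorem of Merkurjev and Panin [MP] and the Brown–Gersten–Quillen spectral sequence. We take from him the use of this filtration. The new step is to replace the differential of the spectral sequence by the motivic operation $\beta\mathrm{Sq}^2$, which exists in every weight. We apply it to étale classes that are motivic by the Beilinson–Lichtenbaum theorem. The resulting classes are supported on closed points of $X$, and these points provide the fields from which we corestrict.

Call a finite Galois module $W$ *of Klein type* if, for every prime $\ell$, the image of the Galois group in the automorphism group of the $\ell$-primary part of $W$ has Sylow $\ell$-subgroups that are cyclic or isomorphic to $(\mathbf Z/2)^2$. Examples are all modules split by a biquadratic extension, and all Tate twists of $\mathbf Z/m$ when $16\nmid m$. Let $n\ge 2$, and let $M$ be a finite Galois module of order invertible in $K$ such that $M(-n)$ is of Klein type. Our main results are as follows.

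- The group $H^n(K,M)$ is generated by the classes $\mathrm{cor}_{L/K}(\chi\cup a_1\cup\dots\cup a_{n-1})$, where $L/K$ is finite separable, $\chi\in H^1(L,M(1-n))$ and $a_i\in L^*$ (Theorem 6.3). In particular $\mathrm{Br}(K)[m]$ is generated by corestrictions of cyclic algebras of degree dividing $m$ whenever $16\nmid m$ (Corollary 6.4).

- The map $H^n(K,M)\to\prod_{v\in S}H^n(K_v,M)$ is surjective for every finite set $S$ of inequivalent absolute values of $K$ (Theorem 7.1).

- These classes lift from the residue field of any local ring over which $M$ is defined (Theorem 7.2). In particular $\mathrm{Br}(\mathcal O)[8]\to\mathrm{Br}(\kappa)[8]$ is surjective for every local ring $\mathcal O$ whose residue field $\kappa$ has characteristic different from $2$.

Along the way we obtain a similar generation theorem for all tori of dimension at most $3$ (Theorem 6.5). Some hypothesis on $M$ is necessary: the first statement fails for a module split by a triquadratic extension (Proposition 6.6). We make no claim about $\mathrm{Br}(K)[2^s]$ when $K(\mu_{2^s})/K$ is non-cyclic of degree at least $8$.

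## 2. Notation and conventions

We write $\bar K$ for a separable closure of $K$, and put $\Gamma_K=\mathrm{Gal}(\bar K/K)$ and $\bar X=X\times_K\bar K$. Étale (hyper)cohomology is denoted by $H^i$, and motivic cohomology by $H^i_{\mathcal M}$. An element of $K^*$, or of the Milnor group $K^M_j(K)$, also stands for its image in Galois cohomology.

Fix a prime $\ell$ different from the characteristic and put $R=\mathbf Z_{(\ell)}$. In sections 3 to 5 we take $\ell=2$. A *lattice* is a free $R$-module of finite rank with an action of a finite group $\Gamma$, or of $\Gamma_K$ through a finite quotient. It is a *permutation* lattice if it has a basis permuted by the group, and it is *invertible* if it is a direct summand of a permutation lattice. A lattice $Q$ is *coflasque* if $H^1(H,Q)=0$ for all subgroups $H$ of $\Gamma$.

Let $R(n)$ be the motivic complex of weight $n$ with coefficients in $R$. For a finitely generated $R$-module $W$ with an action of $\Gamma_K$, we write $W(n)$ for the complex of étale sheaves $W\otimes^{\mathbf L}_R R(n)$. One has $R(1)=\mathbf G_m\otimes R[-1]$. If $W$ is finite, then $W(n)$ is the usual Tate twist ([MVW], Theorem 10.2).

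We use the norm residue theorem of Voevodsky and Rost in its Beilinson–Lichtenbaum form ([V2] for $\ell=2$, and [V3], section 6, in general): for $X$ smooth over $K$,

$$H^i_{\mathcal M}(X,R(n))\xrightarrow{\ \sim\ }H^i(X,R(n))\qquad\text{for } i\le n+1. \tag{1}$$

Thus $H^n(K,R(n))=K^M_n(K)\otimes R$ and $H^{n+1}(K,R(n))=0$. By Shapiro's lemma,

$$H^{n+1}(K,P(n))=0\qquad\text{for every invertible lattice } P. \tag{2}$$

By restriction and corestriction, $H^{n+1}(K,Q(n))$ is therefore killed by a power of $\ell$ for every lattice $Q$.

Let $n\ge1$ and $\epsilon\in\{0,1\}$. An element of $H^{n+\epsilon}(K,W(n))$ is called *decomposable* if it is a sum of classes

$$\mathrm{cor}_{L/K}(\chi\cup y),\qquad \chi\in H^{1+\epsilon}(L,W(1)),\quad y\in K^M_{n-1}(L),$$

where $L/K$ is finite separable. The group is called decomposable if all its elements are. For a finite module $M$ we apply this to $H^n(K,M)$ by taking $W=M(-n)$, one primary component at a time. Decomposable classes are preserved by corestrictions and by morphisms of coefficients. In particular, decomposability of the group passes to direct sums and direct summands of $W$.

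## 3. Coflasque lattices over the Klein four-group

In this section we show that, up to permutation lattices, a single coflasque lattice over the Klein four-group has to be considered. The result is a $2$-local form of Kunyavskiĭ's classification of tori with a biquadratic splitting field [Ku]. We give a direct proof.

Let $V=\{1,h_1,h_2,h_3\}$ be the Klein four-group, and let $H_i=\langle h_i\rangle$. Put $A=\bigoplus_{i=1}^3R[V/H_i]$. Let $\nu\colon R\to A$ send $1$ to the sum of the six basis elements, and put $Q_0=A/\nu(R)$.

**Lemma 3.1.** *Let $Q$ be a coflasque $V$-lattice. There is an exact sequence*
$$0\to R^a\xrightarrow{\ \iota\ }P\to Q\to0 \tag{3}$$
*in which $P$ is a permutation lattice and $V$ acts trivially on $R^a$.*

**Proof.** Put $Q'=Q/Q^V$. This is a lattice without nonzero invariants. Let $e_i\in\mathbf Q[V]$ be the idempotent of the character with kernel $H_i$. Put $Q_i=e_iQ'\subset Q'\otimes\mathbf Q$ and $\widetilde Q=Q_1\oplus Q_2\oplus Q_3$. On $Q'\otimes\mathbf Q$ we have $1+h_i=2e_i$, so
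$$2\widetilde Q\subset Q'\subset\widetilde Q .$$
The $\mathbf F_2$-space $U=Q'/2\widetilde Q$ surjects onto each $Q_i/2$, and the three kernels $U_i$ have zero intersection.

A vector space with three subspaces is a direct sum of one-dimensional such objects and of copies of the plane with three distinct lines (this is the case $D_4$ of Gabriel's theorem [Ga]). Decompose $(U;U_1,U_2,U_3)$ in this way. This gives a basis of each $U/U_i=Q_i/2$, which we lift to a basis of $Q_i$. Since $V$ acts on $Q_i$ by scalars, $Q'$ is a direct sum of lattices of the following forms:
$$\Lambda_S=\{(x_i)_{i\in S}\in R^S:\ \text{the }x_i\text{ are all congruent mod }2\},\qquad \emptyset\ne S\subset\{1,2,3\},$$
$$\Lambda'=\{(x_1,x_2,x_3)\in R^3:\ x_1+x_2+x_3\equiv0 \bmod 2\}.$$
Here $h_i$ fixes the coordinate $x_i$ and changes the sign of the others.

Since $Q$ is coflasque, for each subgroup $H$ the group $H^1(H,Q')$ embeds $V$-equivariantly in $H^2(H,Q^V)$. It is therefore killed by $2$, and $V$ acts trivially on it. This rules out two kinds of summands.

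- On $\Lambda=\Lambda_{\{2,3\}}$ the element $h_1$ acts by $-1$, so $H^1(H_1,\Lambda)=\Lambda/2\Lambda$. The element $h_2$ acts nontrivially on this group, because $(1,1)-h_2(1,1)=(0,2)\notin2\Lambda$. The other sets $S$ with two elements are excluded in the same way.

- The group $H^1(V,\Lambda')=\big((\Lambda'\otimes\mathbf Q)/\Lambda'\big)^V$ contains the class of $\frac12(1,1,1)$, which has order $4$.

The remaining lattices $\Lambda_{\{i\}}$ and $\Lambda_{\{1,2,3\}}$ are the quotients of $R[V/H_i]$ and of $R[V]$ by their invariants. Hence $Q'\simeq P_1/P_1^V$ for some permutation lattice $P_1$. As $\mathrm{Ext}^1_{R[V]}(P_1,Q^V)=0$, the projection $P_1\to Q'$ lifts to $Q$. The resulting map $P_1\oplus Q^V\to Q$ is surjective, and its kernel is isomorphic to $P_1^V$. $\square$

**Proposition 3.2.** *Let $Q$ be a coflasque $V$-lattice. There are an integer $a\ge0$ and a permutation lattice $P$ such that $Q\oplus A^a\simeq Q_0^a\oplus P$.*

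**Proof.** Choose a sequence (3) with $a$ minimal, and write $P$ as a direct sum of lattices $R[V/H]$. The component of $\iota$ in a summand $R=R[V/V]$ takes its values in $2R$. Otherwise it would be surjective, and we could delete this summand and replace $R^a$ by the kernel of the component.

The elements of $2R$, and the invariants of $R[V/H]$ for $H\neq V$, are norms from $H_i$ to $V$ of $H_i$-invariant elements, for suitable $i$. It follows that $\iota$ factors through $\nu^a\colon R^a\to A^a$.

Conversely, $\mathrm{Ext}^1_{R[V]}(Q,A)=\bigoplus_iH^1(H_i,\mathrm{Hom}(Q,R))$. The $i$-th summand is dual to $\widehat H^{-1}(H_i,Q)$, which is isomorphic to $H^1(H_i,Q)=0$. Hence $\nu^a$ factors through $\iota$.

The pushout $\Pi$ of $\iota$ and $\nu^a$ fits into exact sequences
$$0\to P\to\Pi\to Q_0^a\to0,\qquad 0\to A^a\to\Pi\to Q\to0 .$$
The two factorizations show that both sequences split. $\square$

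## 4. The Chow groups of a toric threefold

In this section and the next, $K$ is a perfect field of characteristic different from $2$, and $T$ is a $K$-torus of dimension $3$ with cocharacter group $T_*$. Let $\pi\colon X\to\mathrm{Spec}\,K$ be a smooth projective equivariant compactification of $T$; one exists by [CHS]. Put
$$Y=\mathrm{CH}^1(\bar X)\otimes R,\qquad N=\mathrm{CH}^2(\bar X)\otimes R .$$

We recall some standard facts. The variety $\bar X$ has a cellular decomposition ([Fu], section 5.2). Its Chow groups are therefore free of finite rank, and the intersection pairing $Y\times N\to R$ is perfect. For every power $m$ of $2$, the cohomology of $\bar X$ with coefficients in $\mathbf Z/m$ vanishes in odd degrees, and $H^{2j}(\bar X,\mathbf Z/m(j))=\mathrm{CH}^j(\bar X)/m$.

Dualizing the presentation of $\mathrm{Pic}\,\bar X$ by boundary divisors gives an exact sequence
$$0\to N\to P_X\to T_*\otimes R\to0 \tag{4}$$
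with $P_X$ a permutation lattice. All three lattices are split by the splitting field of $T$. The lattice $N$ is coflasque, because $\mathrm{Pic}\,\bar X$ is flasque (Voskresenskiĭ; see [CS1]).

The map
$$\mathrm{sq}\colon Y\to N/2,\qquad D\mapsto D^2,$$
is additive and Galois-equivariant. So
$$E=\{(D,C)\in Y\times N:\ C\equiv D^2 \bmod 2N\}$$
is a lattice, and there is an exact sequence
$$0\to N\xrightarrow{\ C\mapsto(0,2C)\ }E\to Y\to0. \tag{5}$$
For $n\ge1$, let $\partial\colon H^n(K,Y(n))\to H^{n+1}(K,N(n))$ be its connecting homomorphism. The map $D\mapsto(2D,0)$ lifts multiplication by $2$ on $Y$ to $E$. Hence $2\partial=0$, and signs will play no role below.

**Lemma 4.1.** *The lattice $E$ is invertible, and $\partial$ is surjective.*

**Proof.** Let $F^j$ be the filtration of $K_0(\bar X)$ by codimension of support. The natural map $\mathrm{CH}^j(\bar X)\to F^j/F^{j+1}$ is surjective with torsion kernel, so here it is an isomorphism.

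The map $\xi\mapsto\big(c_1(\xi),\,c_1(\xi)^2-2c_2(\xi)\big)$ is additive and equivariant. It vanishes on $F^3$. It sends the class of the structure sheaf of a curve $C$ to $(0,2C)$, and that of a divisor $D$ to an element with first coordinate $D$. Comparing with (5), we get an isomorphism $(F^1/F^3)\otimes R\simeq E$.

Now $K_0(\bar X)=\mathbf Z\cdot[\mathcal O_{\bar X}]\oplus F^1$. The group $F^3$ is generated by the class of a point, and the Euler characteristic gives an equivariant retraction of $F^3\subset F^1$. So $F^1/F^3$ is a direct summand of $K_0(\bar X)$.

By the theorem of Merkurjev and Panin [MP], for a smooth projective toric variety the Galois module $K_0(\bar X)$ is a direct summand of a permutation module. Thus $E$ is invertible. By (2) we have $H^{n+1}(K,E(n))=0$, so $\partial$ is surjective. $\square$

## 5. A formula for the connecting homomorphism

We keep the notation of section 4 and express $\partial$ by means of a Steenrod operation on $X$.

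Since $X(K)\ne\emptyset$, there is a universal torsor on $X$ under the torus with character group $\mathrm{Pic}\,\bar X$ ([CS2], section 2). It gives a class
$$\eta\in H^2(X,N(1))$$
whose image in $H^2(\bar X,N(1))=N\otimes Y$ is $\sum_i C_i\otimes D_i$, where $(C_i)$ and $(D_i)$ are dual bases of $N$ and $Y$.

Let $n\geq 1$ and $x\in H^n(K,Y(n))$. Using the pairing $N\otimes Y\to R$, form
$$u=\eta\cup\pi^*x\in H^{n+2}(X,R(n+1)).$$
By (1), the class $u$ comes from a unique $\tilde u\in H^{n+2}_{\mathcal M}(X,R(n+1))$. Let $\mathrm{Sq}^2$ be Voevodsky's operation of bidegree $(2,1)$ [V1]. Let $\beta$ be the Bockstein of the sequence $0\to R\xrightarrow{2}R\to\mathbf Z/2\to0$. We define
$$\Theta(x)=\beta\,\mathrm{Sq}^2(\tilde u \bmod 2)\ \in\ H^{n+5}_{\mathcal M}(X,R(n+2)).$$
For a power $m$ of $2$, a subscript $m$ denotes the image of a class in étale cohomology with coefficients reduced modulo $m$.

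**Theorem 5.1.** *For every $x\in H^n(K,Y(n))$ and every power $m$ of $2$, one has*
$$\pi_*\big(\eta_m\cup\Theta(x)_m\big)=(\partial x)_m\qquad\text{in } H^{n+1}(K,N/m(n)).$$

**Proof.** Put $\mathcal C_m(q)=\mathbf R\pi_*\mathbf Z/m(q)$. This is a complex of Galois modules whose odd cohomology vanishes, and
$$\mathcal H^2\mathcal C_m(q)=Y/m(q-1),\qquad \mathcal H^4\mathcal C_m(q)=N/m(q-2).$$
Let $c\in H^i(X,\mathbf Z/m(q))=H^i(K,\mathcal C_m(q))$ and $c'\in H^{i-j}(K,\mathcal H^{j}\mathcal C_m(q))$. We say that $c$ *has leading term $c'$ in degree $j$* if some element of $H^i(K,\tau_{\le j}\mathcal C_m(q))$ maps to both $c$ and $c'$. We follow leading terms through the definition of $\Theta$.

**Step 1:** *the class $u_2$ has leading term $x_2$ in degree $2$.*

Since $N$ is dual to $Y$, the class $\eta_2$ is a morphism $Y/2\,[-2]\to\mathcal C_2(1)$ in the derived category of Galois modules over $\mathbf F_2$. It factors through $\tau_{\le2}\mathcal C_2(1)$. By the choice of $\eta$, it induces the identity on $\mathcal H^2$. Twisting $n$ times and applying this morphism to $x_2$ gives the assertion.

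**Step 2:** *the étale class of $\mathrm{Sq}^2(\tilde u\bmod 2)$ has leading term $\mathrm{sq}_*(x)\in H^n(K,N/2(n))$ in degree $4$.*

The operation $\mathrm{Sq}^2$ is induced by a morphism of motivic spectra $\mathsf M\mathbf Z/2\to\Sigma^{2,1}\mathsf M\mathbf Z/2$ (see [HKØ], Theorem 1.1). In weight $n+1$ this gives a morphism
$$\mathbf Z/2(n+1)\to\mathbf Z/2(n+2)[2]$$
of Nisnevich sheaves of spectra on smooth $K$-schemes. Here a complex is regarded as an Eilenberg–MacLane spectrum. This does not change its hypercohomology, its derived direct images or its truncations (see [Ja] for this formalism).

Localize this morphism for the étale topology, restrict it to $X$, and apply $\mathbf R\pi_*$. We obtain a morphism of étale sheaves of spectra on $\mathrm{Spec}\,K$,
$$s\colon\mathcal C_2(n+1)\to\mathcal C_2(n+2)[2].$$
By construction, $s$ carries the étale class of any motivic class $v$ to the étale class of $\mathrm{Sq}^2v$, over $K$ and over every finite extension of $K$.

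The morphism $s$ need not come from a morphism of complexes. However, truncation is functorial for sheaves of spectra. Hence, if $c$ has leading term $c'$ in degree $2$, then $s(c)$ has leading term $\mathcal H^2(s)_*c'$ in degree $4$. It remains to identify the homomorphism
$$\mathcal H^2(s)\colon H^2(\bar X,\mathbf Z/2(n+1))\to H^4(\bar X,\mathbf Z/2(n+2)).$$

Let $\tau$ be the generator of $H^0_{\mathcal M}(\bar K,\mathbf Z/2(1))$. Every element of the source is the étale class of $\tau^nD$ for some divisor class $D$. The classes $\mathrm{Sq}^1\tau$ and $\mathrm{Sq}^2\tau$ lie in $K_1^M(\bar K)/2$ and $K^M_2(\bar K)/2$, which are zero. The Cartan formula and the identity $\mathrm{Sq}^2D=D^2$ ([V1], section 9) then give
$$\mathrm{Sq}^2(\tau^nD)=\tau^nD^2 .$$
So $\mathcal H^2(s)$ is the map induced by $\mathrm{sq}$, and the assertion follows from Step 1.

**Step 3:** *the class $\Theta(x)_m$ has leading term $(\partial x)_m$ in degree $4$.*

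The class $\Theta(x)_m$ is the image of the class in Step 2 under the connecting map of
$$0\to\mathbf Z/m(n+2)\xrightarrow{\,2\,}\mathbf Z/2m(n+2)\to\mathbf Z/2(n+2)\to0 .$$
Represent the derived direct image of this sequence by a short exact sequence of complexes. Since their odd cohomology vanishes, the sequence remains short exact after applying $\tau_{\le4}$, and also after applying $\mathcal H^4$. The truncated sequence maps to the two others.

By naturality of connecting maps, $\Theta(x)_m$ has leading term $\delta(\mathrm{sq}_*x)$ in degree $4$. Here $\delta$ is the connecting map of the $n$-th twist of
$$0\to N/m\xrightarrow{\,2\,}N/2m\to N/2\to0. \tag{6}$$
The map $E\to N/2m$, $(D,C)\mapsto C$, defines a morphism from (5) to (6). It is reduction modulo $m$ on the left and $\mathrm{sq}$ on the right. Therefore $\delta(\mathrm{sq}_*x)=(\partial x)_m$.

**Step 4:** *if $c\in H^{n+5}(X,\mathbf Z/m(n+2))$ has leading term $c'$ in degree $4$, then $\pi_*(\eta_m\cup c)=c'$.*

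The map $c\mapsto\pi_*(\eta_m\cup c)$ is induced by the composite
$$\mathcal C_m(n+2)\xrightarrow{\ \eta_m\ }N\otimes\mathcal C_m(n+3)[2]\xrightarrow{\ \mathrm{Tr}\ }N/m(n)[-4].$$
The target is concentrated in degree $4$. So the restriction of this composite to $\tau_{\le4}\mathcal C_m(n+2)$ factors through the homomorphism it induces on $\mathcal H^4$. That homomorphism is
$$C\mapsto\sum_i\deg(D_i\cdot C)\,C_i=C .$$
This proves the assertion, and Steps 3 and 4 together give the theorem. $\square$

**Corollary 5.2.** *For every $n\ge1$, the group $H^{n+1}(K,N(n))$ is decomposable.*

**Proof.** Choose a power $m$ of $2$ that kills $H^{n+1}(K,N(n))$. Reduction modulo $m$ is then injective on this group. Let $w$ be one of its elements. By Lemma 4.1 we can write $w=\partial x$.

Consider the coniveau spectral sequence for $H^{n+5}_{\mathcal M}(X,R(n+2))$. A point $p$ of codimension $c$ contributes the group
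$$H^{n+5-2c}_{\mathcal M}(K(p),R(n+2-c)).$$
For $c<3$ the degree exceeds the weight, so this group is zero. Hence $\Theta(x)$ vanishes outside a finite set $\Sigma$ of closed points, and so does $\Theta(x)_m$.

By purity in étale cohomology,
$$\Theta(x)_m=\sum_{p\in\Sigma}i_{p*}(y_p),\qquad y_p\in H^{n-1}(K(p),\mathbf Z/m(n-1)),$$
where $i_p$ is the inclusion of $p$. By the norm residue theorem, $y_p$ comes from an element of $K^M_{n-1}(K(p))$, which we also call $y_p$. Put
$$w'=\sum_{p\in\Sigma}\mathrm{cor}_{K(p)/K}\big(i_p^*\eta\cup y_p\big)\in H^{n+1}(K,N(n)).$$
This class is decomposable. The projection formula and Theorem 5.1 give
$$w'_m=\pi_*(\eta_m\cup\Theta(x)_m)=w_m .$$
Therefore $w=w'$. $\square$

## 6. Generation by classes of degree one

We now pass from the lattice $N$ to finite modules and to tori. The first lemma holds for every prime $\ell$ different from the characteristic.

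**Lemma 6.1.** *Let $0\to Q\to P\to W\to0$ be an exact sequence of Galois modules over $R$, with $P$ a permutation lattice, and let $n\geq1$. If $H^{n+1}(K,Q(n))$ is decomposable, then so is $H^n(K,W(n))$.*

**Proof.** Write $d$ for the connecting maps, and let $x\in H^n(K,W(n))$. By hypothesis
$$dx=\sum_i\mathrm{cor}_{L_i/K}(w_i\cup y_i),\qquad w_i\in H^2(L_i,Q(1)).$$
By (2), we have $w_i=d\chi_i$ for some $\chi_i\in H^1(L_i,W(1))$. Then $x-\sum_i\mathrm{cor}_{L_i/K}(\chi_i\cup y_i)$ comes from $H^n(K,P(n))$, and it suffices to show that this last group is decomposable.

We may assume $P=R[\Gamma_K/\Gamma_L]$. Shapiro's isomorphism is the composite
$$K_n^M(L)\otimes R=H^n(L,R(n))\to H^n(L,P(n))\xrightarrow{\ \mathrm{cor}\ }H^n(K,P(n)),$$
and it sends symbols to decomposable classes. $\square$

**Proposition 6.2.** *Let $K$ be perfect of characteristic different from $2$, and take $\ell=2$. Let $K'/K$ be a Galois extension with group $V$, and let $Q$ be a coflasque $V$-lattice. Then $H^{n+1}(K,Q(n))$ is decomposable for all $n\ge1$.*

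**Proof.** By Proposition 3.2 and (2), it suffices to treat $Q=Q_0$.

Let $T$ be the norm one torus of $K'/K$. It has dimension $3$, and $T_*$ is the augmentation ideal of $\mathbf Z[V]$. Let $N$ be the coflasque $V$-lattice attached to $T$ in section 4. Proposition 3.2 gives
$$N\oplus A^a\simeq Q_0^a\oplus P .$$
By (4), the group $H^1(V,T_*\otimes R)=\mathbf Z/4$ embeds in $H^2(V,N)$. On the other hand, $H^2(V,P)$ is killed by $2$. Hence $a\ge1$, and $Q_0$ is a direct summand of $N\oplus A^a$. We conclude by Corollary 5.2 and (2). $\square$

**Remark.** By (2), the group $H^{n+1}(K,Q_0(n))$ is identified with the group of classes in $H^{n+1}(K,\mathbf Z/2)$ that vanish over each of the three quadratic subfields of $K'$. The proposition says that these classes are generated, under corestrictions and products with symbols, by the Brauer classes with the same vanishing property.

**Theorem 6.3.** *Let $K$ be any field, let $n\ge1$, and let $M$ be a finite Galois module of order invertible in $K$. Assume that $M(-n)$ is of Klein type. Then $H^n(K,M)$ is generated by the classes*
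$$\mathrm{cor}_{L/K}(\chi\cup a_1\cup\dots\cup a_{n-1}),$$
*where $L/K$ is finite separable, $\chi\in H^1(L,M(1-n))$ and $a_1,\dots,a_{n-1}\in L^*$.*

**Proof.** We may assume that $M$ is killed by a power $m$ of a prime $\ell$. We may also assume that $K$ is perfect. Indeed, passing to the perfect closure changes neither the absolute Galois group nor the groups $L^*/L^{*m}$.

Put $W=M(-n)$, and let $\Gamma$ be the image of $\Gamma_K$ in $\mathrm{Aut}(W)$. Let $K_1$ be the fixed field of a Sylow $\ell$-subgroup of $\Gamma$. As $[K_1:K]$ is prime to $\ell$, the corestriction $H^n(K_1,M)\to H^n(K,M)$ is surjective. So we may assume that $\Gamma$ is cyclic, or that $\ell=2$ and $\Gamma=V$.

Choose a permutation $\mathbf Z[\Gamma]$-module of finite rank with a map to $W$ that is surjective on $H$-invariants for every subgroup $H$. The kernel is coflasque. After tensoring with $R$, we get an exact sequence $0\to Q\to P\to W\to0$.

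If $\Gamma$ is cyclic, every coflasque $\mathbf Z[\Gamma]$-lattice is invertible, by the theorem of Endo and Miyata ([EM]; see also [CS1]). Then $H^{n+1}(K,Q(n))=0$ by (2). If $\Gamma=V$, this group is decomposable by Proposition 6.2. In both cases Lemma 6.1 finishes the proof. $\square$

**Corollary 6.4.** *Let $m$ be invertible in $K$ and not divisible by $16$. Then Theorem 6.3 applies to $M=\mathbf Z/m(j)$ for all $j$ and $n$. In particular, $\mathrm{Br}(K)[m]$ is generated by corestrictions of cyclic algebras of degree dividing $m$ over finite separable extensions of $K$.*

**Proof.** If $\ell^r$ divides $m$, the group $(\mathbf Z/\ell^r)^*$ is cyclic unless $\ell^r=8$, in which case it is isomorphic to $V$. So every Tate twist of $\mathbf Z/m$ is of Klein type.

For the last assertion take $n=2$ and $M=\mu_m$. Then $\chi\in H^1(L,\mathbf Z/m)$, and $\chi\cup a$ is the class of a cyclic algebra. $\square$

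**Remark.** For $m=8$, symbol algebras over extensions of $K(\mu_8)$ do not suffice, even together with all classes killed by $4$. Take $K=\mathbf Q_2((t))$ and let $\chi$ be an unramified character of $\mathbf Q_2$ of order $8$. Identify characters with homomorphisms on $\mathbf Q_2^*$ by local class field theory.

A character killed by $4$ vanishes on $16$. So does the corestriction of a character of $\mathbf Q_2(\mu_8)$ killed by $8$, because $16=(\sqrt2)^8$. However $\chi(16)\neq0$. Taking residues at $t$, we see that $\chi\cup t$ does not lie in
$$\mathrm{Br}(K)[4]+\mathrm{cor}\big(\mathrm{Br}(K(\mu_8))[8]\big).$$

The same arguments apply to tori.

**Theorem 6.5.** *Let $K$ be perfect of characteristic different from $2$. Let $T$ be a $K$-torus that has dimension at most $3$ or is split by a biquadratic extension. For every $n\ge1$, the $\mathbf Z_{(2)}$-module $H^n(K,T_*\otimes\mathbf Z_{(2)}(n))$ is generated by the classes $\mathrm{cor}_{L/K}(t\cup y)$, with $L/K$ finite, $t\in T(L)$ and $y\in K^M_{n-1}(L)$.*

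**Proof.** We have $H^1(L,T_*\otimes R(1))=T(L)\otimes R$, so the claim is that the group is decomposable.

In the first case we multiply $T$ by a split torus to make its dimension $3$, and apply Lemma 6.1 and Corollary 5.2 to the sequence (4). In the second case we take a resolution of $T_*$ with coflasque kernel, as in the proof of Theorem 6.3, and apply Lemma 6.1 and Proposition 6.2. $\square$

**Remark.** For $n=2$ these classes are the images of the generators of Somekawa's group $K(K;T,\mathbf G_m)$. For these tori we thus obtain, at the prime $2$, the surjectivity in the motivic interpretation of that group proposed by Yamazaki [Ya]. We say nothing about injectivity.

We end this section with an elementary example, which shows that the group $V$ cannot be replaced by $(\mathbf Z/2)^3$ in Theorem 6.3.

**Proposition 6.6.** *Let $K=\mathbf C((t_1))((t_2))((t_3))$. There is a finite $2$-primary module $M$, split by $K(\sqrt{t_1},\sqrt{t_2},\sqrt{t_3})$, such that $H^2(K,M)$ is not decomposable.*

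**Proof.** Take $\ell=2$, and let $\Gamma=(\mathbf Z/2)^3$ be the Galois group of this extension. Put $A'=\bigoplus_HR[\Gamma/H]$, where $H$ runs over the seven subgroups of index $2$. Let $Q$ be the quotient of $A'$ by the diagonal copy of $R$.

For a finite extension $L/K$, formula (2) identifies $H^{n+1}(L,Q(n))$ with the kernel of
$$H^{n+2}(L,R(n))\to H^{n+2}(L,A'(n)).$$
Moreover
$$H^{n+2}(L,R(n))=H^{n+1}(L,\mathbf Q_2/\mathbf Z_2(n))\simeq\mathrm{Hom}\big(\textstyle\bigwedge^{n+1}G_L,\ \mathbf Q_2/\mathbf Z_2\big),$$
where $G_L\simeq\mathbf Z_2^3$ is the pro-$2$ part of $\Gamma_L$. For $L=K$ and $n=2$ this gives $H^3(K,Q(2))\simeq\mathbf Z/2$.

We claim that $H^2(L,Q(1))=0$ for every finite $L/K$. If $[L:K]$ is even, then $L$ contains a quadratic extension of $K$, so $R\to A'$ splits over $L$. If $[L:K]$ is odd, then $G_L=G_K$. Any two elements of $\mathbf Z_2^3$ lie in a common subgroup of index $2$, so an alternating form that vanishes on all such subgroups is zero. This proves the claim, and shows that $H^3(K,Q(2))$ has no nonzero decomposable element.

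Finally, $Q\otimes\mathbf Q\simeq\mathbf Q[\Gamma]\oplus\mathbf Q^5$. So $Q$ embeds in $R[\Gamma]\oplus R^5$ with a finite cokernel $W$. Put $M=W(2)$. The connecting map $H^2(K,M)\to H^3(K,Q(2))$ is surjective by (2), and it preserves decomposable classes. Hence $H^2(K,M)$ is not decomposable. $\square$

## 7. Valued fields and local rings

A class $\chi$ of degree one need not lift or admit a global approximation, but it always does so after a suitable extension. In a decomposable class of degree $n\ge2$, the factor $a_1$ can be used to cancel the unwanted contributions of that extension. This gives the following two theorems.

**Theorem 7.1.** *Let $K$ be a field, and let $S$ be a finite set of pairwise inequivalent nontrivial absolute values of $K$, with completions $K_v$. Let $n\ge2$, and let $M$ be a finite Galois module of order invertible in $K$ such that $M(-n)$ is of Klein type. Then the map*
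$$H^n(K,M)\to\prod_{v\in S}H^n(K_v,M)$$
*is surjective. This holds in particular for $M=\mathbf Z/m(j)$, with $m$ invertible in $K$ and $16\nmid m$.*

**Proof.** Let $m$ be the exponent of $M$, and fix $v\in S$. The module $M(-n)$ is still of Klein type over $K_v$. By Theorem 6.3, it suffices to find a class over $K$ that vanishes at the other elements of $S$ and has prescribed localization
$$c=\mathrm{cor}_{F/K_v}(\chi\cup a_1\cup\dots\cup a_{n-1})$$
at $v$. Here $F/K_v$ is finite separable, $\chi\in H^1(F,M(1-n))$ and $a_i\in F^*$.

By Krasner's lemma, $\Gamma_{K_v}$ is a closed subgroup of $\Gamma_K$. Its open subgroup $\Gamma_F$ is the intersection of the groups $\Gamma_L$, where $L\subset F$ is finite separable over $K$. For $L$ large enough, $\Gamma_L\cap\Gamma_{K_v}=\Gamma_F$, and $\chi$ is the restriction of a class $\chi'\in H^1(L,M(1-n))$. Then $F=L_w$, where $w$ is the absolute value of $L$ induced by $F$.

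The $m$-th powers form an open subgroup of the multiplicative group of each completion of $L$. By weak approximation in $L$, there are $b_1,\dots,b_{n-1}\in L^*$ such that

- $b_i\equiv a_i$ modulo $L_w^{*m}$ for every $i$;
- $b_1$ is an $m$-th power at every place $w'\neq w$ of $L$ above $S$.

A localization of a corestriction is the sum of the local corestrictions. So $\mathrm{cor}_{L/K}(\chi'\cup b_1\cup\dots\cup b_{n-1})$ has the required localizations. $\square$

**Theorem 7.2.** *Let $\mathcal O$ be a local ring with residue field $\kappa$, and let $n\ge2$. Let $M$ be a locally constant étale sheaf of finite abelian groups on $\mathrm{Spec}\,\mathcal O$, killed by an integer $m$ invertible in $\mathcal O$. Assume that the $\Gamma_\kappa$-module $M(-n)$ is of Klein type. Then $H^n(\mathcal O,M)\to H^n(\kappa,M)$ is surjective.*

**Proof.** By Theorem 6.3 it suffices to lift a class
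$$c=\mathrm{cor}_{L/\kappa}(\chi\cup a_1\cup\dots\cup a_{n-1}).$$

Choose an affine étale morphism $f\colon U\to\mathrm{Spec}\,\mathcal O$ and a point $\mathfrak q$ of its closed fibre with residue field $L$. The henselization of $U$ at $\mathfrak q$ has the same $H^1$ as $L$ with coefficients in $M(1-n)$. After replacing $U$ by an étale neighbourhood of $\mathfrak q$ with the same residue field, we may therefore assume that $\chi$ extends to a class $\tilde\chi\in H^1(U,M(1-n))$. After shrinking $U$, we may also assume that its closed fibre is $\mathrm{Spec}\,L$.

By Zariski's main theorem there is an open immersion $j\colon U\to\mathrm{Spec}\,B$ with $B$ finite over $\mathcal O$. Let $I\subset B$ be an ideal defining the complement $Z$ of $U$. Then $\mathfrak q$ is a maximal ideal of $B$, we have $I+\mathfrak q=B$, and all other maximal ideals contain $I$. Choose $b_i\in B$ with
$$b_i\equiv a_i \bmod\mathfrak q,\qquad b_i\equiv1\bmod I .$$
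These elements are units.

The Kummer class of $b_1$ vanishes on $Z$, so it comes from a class $\gamma\in H^1(B,j_!\mu_m)$. Using the pairing $\mathbf Rj_*M(1-n)\otimes j_!\mu_m\to j_!M(2-n)$, form
$$\tilde\chi\cup\gamma\cup b_2\cup\dots\cup b_{n-1}\ \in\ H^n(B,j_!f^*M)=H^n(\mathcal O,f_!f^*M).$$
Let $\tilde c\in H^n(\mathcal O,M)$ be its image under the trace $f_!f^*M\to M$.

All these constructions commute with base change to $\kappa$. Over $\kappa$, the morphism $f$ becomes $\mathrm{Spec}\,L\to\mathrm{Spec}\,\kappa$, the trace induces $\mathrm{cor}_{L/\kappa}$, and $\gamma$ becomes the Kummer class of $a_1$. Hence $\tilde c$ lifts $c$. $\square$

**Corollary 7.3.** *Let $\mathcal O$ be a local ring with residue field $\kappa$, and let $m$ be invertible in $\mathcal O$ and not divisible by $16$. Then $\mathrm{Br}(\mathcal O)[m]\to\mathrm{Br}(\kappa)[m]$ is surjective.*

**Proof.** Apply Theorem 7.2 with $n=2$ and $M=\mu_m$. The Kummer sequence identifies $H^2(\mathcal O,\mu_m)$ with $H^2(\mathcal O,\mathbf G_m)[m]$. By Gabber's theorem [Gb], every torsion class in $H^2(\mathcal O,\mathbf G_m)$ is represented by an Azumaya algebra. $\square$
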